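\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\let\mc\mathcal
\let\geq\geqslant
\let\leq\leqslant
\let\gm\gamma
\let\Dl\Delta
\let\La\Lambda
\let\eps\varepsilon
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Pb{{\mathbb P}}
\def\Oc{{\mathcal O}}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Coalescing eigenvalues and Birkhoff normal forms]{Unsolvable degenerate Riemann-Hilbert-Birkhoff problems, coalescing eigenvalues, and sharpness of Turrittin's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

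\begin{abstract}
By a theorem of H.L.\,Turrittin, a linear differential system whose leading coefficient has simple spectrum can be reduced to Birkhoff normal form by a meromorphic transformation which preserves its Poincar\'e rank. We prove that this fails under the mildest degeneration. In every Poincar\'e rank $r\geq1$, there are systems whose leading coefficient is diagonal, with only double eigenvalues, and which admit no such reduction. Birkhoff's problem thus has a negative answer for unramified singularities, and in particular for the rank one systems with coalescing eigenvalues. We also show that our examples are as far from being reducible as possible, up to a logarithmic factor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the existence of Birkhoff normal forms when eigenvalues coalesce. Consider, near $z=\infty$, an $n\times n$ system of Poincar\'e rank $r\geq 1$,
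\begin{equation}\label{sys}
z\frac{dY}{dz}=A(z)Y,\qquad A(z)=\La z^r+O(z^{r-1}).
\end{equation}
It is in \emph{Birkhoff normal form} if $A(z)$ is a polynomial. G.D.\,Birkhoff \cite{Bir13} asserted that this can always be achieved by a gauge transformation holomorphic at $\infty$. After the counterexamples of F.R.\,Gantmacher and P.\,Masani \cite{Gan59,Mas59}, H.L.\,Turrittin \cite{Tur63} allowed meromorphic transformations. He proved that a polynomial form then always exists, and that its degree can be taken equal to $r$ if $\La$ has distinct eigenvalues.

\smallskip
\emph{Birkhoff's reduction problem} asks whether degree $r$ always suffices. The answer is positive for $n=2$ \cite{JLP76}, for $n=3$ \cite{Bal89}, for irreducible systems \cite{Bol94}, and for $n=4,5$ when there are two irreducible blocks \cite{Bol99}. Bounds for the degree needed in general are given in \cite{GV09}. The problem is surveyed in \cite{Bal04}, and it is recorded as open in \cite{BMM06}.

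\smallskip
The first case beyond Turrittin's theorem is that of a \emph{diagonal} matrix $\La$ with multiple eigenvalues. For $r=1$, such systems appear at the semisimple coalescence points of Frobenius manifolds. Their deformations were studied by G.\,Cotti, B.\,Dubrovin and D.\,Guzzetti \cite{CDG19}, and by C.\,Sabbah \cite{Sab21}. In \cite{Cot21}, Cotti proved that the solvability of the corresponding Riemann-Hilbert-Birkhoff (RHB) boundary value problem is an open condition on the eigenvalues of $\La$, and he deduced the convergence of semisimple WDVV potentials. In these results a normal form at the coalescence point is part of the data. Its existence, for $r=1$ and $\La$ diagonal with multiple eigenvalues, is the case left aside by Q.\,Tang and X.\,Xu \cite[\S6.2]{TX24}. Our main result shows that it may fail, even if no eigenvalue is more than double.

\begin{thm}\label{main}
Let $r\geq1$, and let $\La$ be any diagonal matrix having at least $2\cdot10^7$ eigenvalues of multiplicity exactly two. There exists a system \eqref{sys}, with
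\[
A(z)=\La z^r+A_0+A_1z^{-1}+\dots+A_dz^{-d},
\]
which is not meromorphically equivalent at $\infty$ to any system $z\,dY/dz=B(z)Y$ with $B$ a polynomial of degree at most $r$.
\end{thm}

No condition is imposed on the leading coefficient of $B$, nor on its exponents at $0$ and $\infty$. The singularity in Theorem \ref{main} is unramified: its formal solutions involve no roots of $z$. The multiplicity two is the least possible, by Turrittin's theorem. The number $2\cdot 10^7$ comes from crude estimates, and we do not determine its best value.

\smallskip
The failure can be measured. The admissible choices of local forms at $0$ and $\infty$ define vector bundles $\bigoplus_j\Oc(a_j)$ on $\Pb^1$. We call \emph{defect} the minimum of $\sum_j|a_j|$ over all these choices. It vanishes exactly when Birkhoff's problem is solvable.

\begin{thm}\label{main2}
An unramified system of dimension $n$ and Poincar\'e rank $r$ has defect at most $rn^2$. There is an absolute constant $c>0$ such that, for every $r\geq1$ and infinitely many $n$, some system \eqref{sys} with $\La$ diagonal and all eigenvalues double has defect at least $c\,rn^2/(\log n)^3$.
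\end{thm}

Our starting point is the mechanism behind A.A.\,Bolibruch's counterexamples to Hilbert's 21st problem \cite{Bol90,AB94}. At a Fuchsian point, a Jordan block forces the exponents to be monotone along an invariant flag, while the subbundles of a trivial bundle have non-positive degree. Together these two facts force exact equalities, which can be contradicted by a congruence. At an irregular point, monotonicity holds only up to an error $r$, and the congruence is lost.

We replace it by an obstruction which tolerates errors. The system is built from many small irreducible or rank one blocks, each imposing one approximate linear equation on the exponents. The equations say that certain second differences of a function on a cyclic group are small. A discrete form of an inequality of A.\,Marchaud \cite{Mar27} then shows that the function is nearly constant. One more block, of large dimension, is designed so that its bundle is very far from trivial whenever its exponents are nearly constant.

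\smallskip
\noindent{\bf Structure of the paper.} In Section \ref{sec2} we state the inverse problem in terms of lattices, and we prove the local lemmas on their splitting and monotonicity.

Section \ref{sec3} contains the construction of the systems.

In Section \ref{sec4} we bound their defect from below and prove Theorem \ref{main}.

In Section \ref{sec5} we show that logarithmic terms at $\infty$ are necessary in any unramified counterexample, and we complete the proof of Theorem \ref{main2}.

\section{Riemann-Hilbert-Birkhoff inverse problems and lattices}\label{sec2}

\subsection{The inverse problem}
Throughout, $r\geq1$ is fixed, and we set
\[
\theta:=z\frac{d}{dz},\qquad t:=z^{-1},\qquad R:=\C[z,z^{-1}],\qquad \Oc_0:=\C[\![z]\!],\qquad \Oc_\infty:=\C[\![t]\!].
\]
The fraction fields of $\Oc_0$ and $\Oc_\infty$ are denoted by $K_0$ and $K_\infty$.

\begin{prob}\label{prob}
Given \eqref{sys}, is there an invertible matrix $G$, meromorphic at $z=\infty$, such that $B:=G^{-1}AG-G^{-1}\theta G$ is a polynomial of degree at most $r$?
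\end{prob}

A \emph{connection} over $R$, $K_0$ or $K_\infty$ is a free module of finite rank with a $\C$-linear operator $\theta$ satisfying the Leibniz rule. A matrix $A\in M_n(R)$ defines a connection $M$ over $R$, with a basis $y=(y_1,\dots,y_n)^T$ such that $\theta y=Ay$. Changes of basis are gauge transformations. We say that $M$ is \emph{regular at $0$} if its matrix in some basis is a polynomial in $z$. By Turrittin's result quoted above, every system \eqref{sys} is meromorphically equivalent at $\infty$ to the system of such a connection. We put
\[
\widehat M_0:=K_0\otimes_RM,\qquad \widehat M_\infty:=K_\infty\otimes_RM.
\]

\subsection{Admissible lattices and defect}

\begin{defn}
An $\Oc_0$-lattice $H$ in a connection over $K_0$ is \emph{admissible} if $\theta H\subseteq H$. An $\Oc_\infty$-lattice $L$ in a connection over $K_\infty$ is \emph{admissible} if $t^r\theta L\subseteq L$.
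\end{defn}

Admissible lattices induce admissible lattices on subconnections, by intersection, and on quotients, by projection. Two lattices $H\subset\widehat M_0$ and $L\subset\widehat M_\infty$ define a vector bundle $E(H,L)$ on $\Pb^1$: it restricts to $M$ on $\C^*$, and its completed stalks at $0$ and $\infty$ are $H$ and $L$.

For a bundle $E\cong\bigoplus_j\Oc(a_j)$ on $\Pb^1$, set $\Phi(E):=\sum_j|a_j|$. Then
\begin{equation}\label{Phi}
\Phi(E)=h^0(E(-1))+h^1(E(-1)),\qquad \deg E=h^0(E(-1))-h^1(E(-1)).
\end{equation}
The function $\Phi$ is additive on direct sums, and $|\deg E|\leq\Phi(E)$. If $E'\subset E$ has a quotient of length one, the cohomology sequence gives
\begin{equation}\label{lip}
|\Phi(E)-\Phi(E')|=1.
\end{equation}

\begin{defn}
The \emph{defect} $\dft(M)$ of a connection $M$, regular at $0$, is the minimum of $\Phi(E(H,L))$ over all admissible lattices $H\subset\widehat M_0$ and $L\subset\widehat M_\infty$.
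\end{defn}

The next lemma is standard, cf.\ \cite[Ch.\,IV]{Sab07}.

\begin{lem}\label{equiv}
Let $M$ be regular at $0$, with matrix $A$. Problem \ref{prob} is solvable for $A$ if and only if $\dft(M)=0$.
\end{lem}
\begin{proof}
Let $G$ be a solution. It satisfies the linear equation $\theta G=AG-GB$, so it extends to an invertible holomorphic matrix on $\C^*$. Both systems have a regular singularity at $0$, hence $G$ and $G^{-1}$ are meromorphic there. Thus $G\in GL_n(R)$. The basis $G^{-1}y$ of $M$ spans admissible lattices at $0$ and $\infty$, and it trivializes the resulting bundle.

Conversely, if $H,L$ are admissible and $E(H,L)$ is trivial, then the matrix of $\theta$ in a basis of global sections is a polynomial of degree at most $r$.
\end{proof}

The same argument shows that the defect depends only on the meromorphic equivalence class of the system at $\infty$.

\subsection{Splitting of admissible lattices}
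We treat the two singular points together. The letters $K,\Oc,\pi$ stand for $K_0,\Oc_0,z$ at $0$, and for $K_\infty,\Oc_\infty,t$ at $\infty$. A \emph{line} is a connection $Ke$ with $\theta e=qe$, where
\[
q=\gm\quad\text{at }0,\qquad\qquad q=uz^r+\gm\quad\text{at }\infty,\qquad\qquad \gm,u\in\C.
\]
Its \emph{type} is the class of $\gm$ modulo $\Z$ in the first case, and the number $u$ in the second. If $Ke$ and $Ke'$ are lines of different types, and $\theta e=qe$, then $\theta-q$ is bijective on $Ke'$. In particular the two lines are not isomorphic. A connection over $K$ is \emph{triangular} if it is an iterated extension of lines.

We need the classical splitting lemma in the following form.

\begin{lem}\label{split}
A triangular connection $V$ has a unique decomposition $V=\bigoplus_\tau V_\tau$ into subconnections such that all composition factors of $V_\tau$ have type $\tau$. It is compatible with subconnections and quotients. Every admissible lattice $\mc L\subset V$ is the direct sum of the lattices $\mc L\cap V_\tau$.
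\end{lem}
\begin{proof}
Uniqueness and compatibility hold because lines of different types are not isomorphic. An admissible lattice exists, by rescaling a triangular basis. Let $\mc L$ be any admissible lattice, and put $T:=\theta$ at $0$ and $T:=t^r\theta$ at $\infty$.

The operator $T$ acts on the finite-dimensional spaces $\mc L/\pi^p\mc L$. Filter them by a composition series of $V$ and by the powers of $\pi$. One sees that the eigenvalues of $T$ lie in the classes $\gm+\Z$ of the composition factors at $0$, and that they are the numbers $u$ at $\infty$. Group the generalized eigenspaces by type and pass to the limit over $p$. This gives $\mc L=\bigoplus_\tau\mc L_\tau$.

Multiplication by $\pi$ preserves each $\mc L_\tau$. At $0$ this follows from $Tz=z(T+1)$. At $\infty$ it follows from the fact that $({\rm ad}\,T)^j(t)$ is a multiple of $t^{1+jr}$, which vanishes on $\mc L/t^p\mc L$ for large $j$. Hence $\mc L_\tau$ is an admissible lattice in a subconnection. Each composition factor of this subconnection contributes an eigenvalue of $T$ on $\mc L_\tau/\pi\mc L_\tau$, so it has type $\tau$.
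\end{proof}

\subsection{Links and monotonicity}
Let $V$ be an extension of a line by itself, with a basis $e,\tilde e$ such that
\begin{equation}\label{ext}
\theta e=qe,\qquad \theta\tilde e=q\tilde e+ge,\qquad g\in K.
\end{equation}
Replacing $\tilde e$ by $\tilde e+fe$ changes $g$ by $\theta f$. The constant term of $g$ is therefore independent of the lift $\tilde e$. We call it the \emph{link}. It is non-zero exactly when the formal solutions contain a logarithm.

\begin{lem}\label{mono}
Assume that the link of \eqref{ext} is non-zero. Let $\mc L\subset V$ be an admissible lattice, inducing $\pi^{-w}\Oc e$ on $Ke$ and $\pi^{-w'}\Oc\tilde e$ on $V/Ke$. Then
\[
w\geq w'\quad\text{at }0,\qquad\qquad w\geq w'-r\quad\text{at }\infty.
\]
\end{lem}
\begin{proof}
Choose the lift so that $\pi^{-w'}\tilde e\in\mc L$. Then $\mc L$ contains
\[
(\theta-q+w')(z^{-w'}\tilde e)=z^{-w'}ge\quad\text{at }0,\qquad
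t^r(\theta-q-w')(t^{-w'}\tilde e)=t^{r-w'}ge\quad\text{at }\infty.
\]
Since $g$ has a non-zero constant term, its $\pi$-adic order is at most $0$.
\end{proof}

\section{Construction of the systems}\label{sec3}

Fix an integer $m\geq10$, and set
\[
N:=2^m-1,\qquad \ell:=2N,\qquad P:=2m+1,\qquad I:=\Z/\ell\Z.
\]
Since $\ell$ is even, the elements of $I$ have a parity. For $a\in I$, let $\gm_a\in[0,1)$ be the representative of $a/\ell$ modulo $\Z$. The numbers $\gm_a$ are distinct modulo $\Z$. Finally, fix arbitrary pairwise distinct complex numbers
\[
u_{i,a},\qquad 1\leq i\leq P,\quad a\in I.
\]
For a function $x$ on a finite set, $\|x\|$ denotes the sum of the absolute values of $x$.

\subsection{Blocks}\label{blocks}
Let $1\leq i\leq P$, and let $S=\{a_1,\dots,a_p\}$ and $T$ be subsets of $I$ of the same cardinality, such that
\[
\delta:=\sum_{a\in S}\gm_a-\sum_{c\in T}\gm_c\in\Z.
\]
Choose numbers $v_j\in\gm_{a_j}+\Z$ with $\sum_jv_j=\sum_{c\in T}\gm_c$. Consider the connection
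\begin{equation}\label{block}
\begin{aligned}
\theta y_j&=(u_{i,a_j}z^r+v_j)\,y_j+y_{j+1},\qquad 1\leq j<p,\\
\theta y_p&=(u_{i,a_p}z^r+v_p)\,y_p+\sum_{j<p}\kappa_jy_j.
\end{aligned}
\end{equation}
At $z=0$ its matrix has characteristic polynomial
\[
\prod_{j=1}^p(\lambda-v_j)-\sum_{j<p}\kappa_j\prod_{k<j}(\lambda-v_k).
\]
The products in the sum form a basis of the polynomials of degree at most $p-2$. So there is a unique choice of the constants $\kappa_j$ for which the characteristic polynomial equals $\prod_{c\in T}(\lambda-\gm_c)$. This is the construction of L.\,Mirsky \cite{Mir58}. With this choice, we call \eqref{block} a \emph{block $\mc B$ of level $i$ and support $(S,T)$}.

We use two classical formal normal forms \cite{Was65}.
\begin{enumerate}
\item The residue at $0$ has eigenvalues which are distinct modulo $\Z$. Hence the lattice $\bigoplus_j\Oc_0y_j$ has a basis $(f_c)_{c\in T}$ with $\theta f_c=\gm_cf_c$.
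\item The matrix of \eqref{block} is $Uz^r+V$, with $V$ constant and $U$ diagonal with distinct entries. Hence the lattice $\bigoplus_j\Oc_\infty y_j$ has a basis $\hat e_j\equiv y_j \pmod t$ with $\theta\hat e_j=(u_{i,a_j}z^r+v_j)\hat e_j$.
\end{enumerate}
Put $e_{a_j}:=t^{v_j-\gm_{a_j}}\hat e_j$, so that
\[
\theta e_a=(u_{i,a}z^r+\gm_a)e_a,\qquad a\in S.
\]
By Lemma \ref{split}, the admissible lattices of $\mc B$ are exactly
\begin{equation}\label{xw}
\bigoplus_{c\in T}z^{-x_c}\Oc_0f_c\quad\text{and}\quad\bigoplus_{a\in S}t^{-w_a}\Oc_\infty e_a,\qquad x\in\Z^T,\quad w\in\Z^S.
\end{equation}
Denote by $E_{\mc B}(x,w)$ the corresponding bundle. It is trivial for $x=0$ and $w_{a_j}=v_j-\gm_{a_j}$, and its degree increases by one with each coordinate of $(x,w)$. Therefore
\begin{equation}\label{deg}
\deg E_{\mc B}(x,w)=\sum_{c\in T}x_c+\sum_{a\in S}w_a+\delta.
\end{equation}
Moreover, \eqref{lip} gives
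\begin{equation}\label{lip2}
|\Phi(E_{\mc B}(x,w))-\Phi(E_{\mc B}(x',w'))|\leq\|x-x'\|+\|w-w'\|.
\end{equation}

\subsection{An unbalanced block}
Let $\mc B_*$ be the block of level $P$ in which $S=T$ is the set of the $N$ odd elements of $I$, and
\[
a_j:=2j-1,\qquad v_j:=\gm_{a_j}+r\rho_j,\qquad \rho_j:=j-\frac{N+1}{2},\qquad 1\leq j\leq N.
\]
The $\rho_j$ are integers with sum zero, because $N$ is odd.

\begin{lem}\label{oper}
If $x$ is a constant function, then $\Phi(E_{\mc B_*}(x,-x))=r(N^2-1)/4$.
\end{lem}
\begin{proof}
For constant $x$, multiplication by a power of $z$ identifies $E_{\mc B_*}(x,-x)$ with $E_{\mc B_*}(0,0)$. Put $y_j':=t^{r\rho_j}y_j$. By \eqref{block},
\begin{align*}
\theta y'_j&=(u_{P,a_j}z^r+\gm_{a_j})y'_j+z^ry'_{j+1},\qquad j<N,\\
\theta y'_N&=(u_{P,a_N}z^r+\gm_{a_N})y'_N+\sum_{j<N}\kappa_jt^{r(N-j)}y'_j.
\end{align*}
Thus $L':=\bigoplus_j\Oc_\infty y'_j$ is admissible. By Lemma \ref{split}, $L'=\bigoplus_jt^{k_j}\Oc_\infty\hat e_j$ for some integers $k_j$.

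The $\hat e_j$-coordinate of $y'_j$ has order exactly $r\rho_j$, so $k_j\leq r\rho_j$. Comparing determinants gives $\sum_jk_j=\sum_jr\rho_j$. Hence $k_j=r\rho_j$ for all $j$, that is, $L'=\bigoplus_j\Oc_\infty e_{a_j}$.

The bundle $E_{\mc B_*}(0,0)$ therefore has the basis $(y_j)$ at $0$ and the basis $(t^{r\rho_j}y_j)$ at $\infty$. It is isomorphic to $\bigoplus_j\Oc(-r\rho_j)$, and $\sum_j|\rho_j|=(N^2-1)/4$.
\end{proof}

\subsection{Layers}
A \emph{layer of level $i$} is a direct sum of blocks of level $i$ such that both the sets $S$ and the sets $T$ form partitions of $I$. It has rank $\ell$. At $0$ it is a direct sum of lines of types $\gm_a$, and at $\infty$ it is a direct sum of lines of types $u_{i,a}$, one for each $a\in I$. Its admissible lattices are parametrized, as in \eqref{xw}, by pairs $x,w\in\Z^I$. The corresponding bundle is the direct sum of the bundles of the blocks. The numbers $\delta$ of the blocks add up to zero, so this bundle has degree $\sum_{a\in I}(x_a+w_a)$.

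For $1\leq i\leq P$, put $i^*:=2P+1-i$. We define layers $M^1,\dots,M^{2P}$, where $M^i$ and $M^{i^*}$ both have level $i$.
\begin{enumerate}
\item[(L1)] For $1\leq i\leq P$, the layer $M^i$ is the sum of the rank one blocks with $S=T=\{a\}$, $a\in I$.
\item[(L2)] Label the indices $1\leq i\leq 2m$ by the pairs $(h,s)$ with
\[
h\in\{2,4,\dots,2^m\},\qquad s\in\{1,h+1\}.
\]
The layer $M^{i^*}$ is a sum of $N$ blocks of rank two, with supports
\[
S=\{a,\ a+s+h\},\qquad T=\{a+h,\ a+s\},\qquad a\in I\text{ even}.
\]
\item[(L3)] The layer $M^{P^*}$ is the sum of $\mc B_*$ and of the rank one blocks with $S=T=\{a\}$, $a\in I$ even.
\end{enumerate}
In (L2), $h$ is even and $s$ is odd, so the sets $S$ and the sets $T$ do form partitions of $I$. The elements of $S$ and of $T$ have the same sum in $I$, so $\delta\in\{-1,0,1\}$. The choice of the numbers $v_j$ in these blocks is immaterial.

\subsection{Gluing of the layers}
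Let $y^k$ be the basis of $M^k$, and $A^k$ its matrix. Given matrices $X^{k'k}\in M_\ell(R)$ for $k<k'$, define a connection $M$ of rank $2P\ell$ by
\begin{equation}\label{total}
\theta y^{k'}=A^{k'}y^{k'}+\sum_{k<k'}X^{k'k}y^k,\qquad 1\leq k'\leq 2P.
\end{equation}
The span $F_k$ of $y^1,\dots,y^k$ is a subconnection, and $F_k/F_{k-1}=M^k$. Both $\widehat M_0$ and $\widehat M_\infty$ are triangular.

Suppose that a type $\tau$, at $0$ or at $\infty$, occurs in the layers $M^k$ and $M^{k'}$, with $k<k'$, and in no layer between them. The $\tau$-component of the completion of $F_{k'}/F_{k-1}$ is then an extension of the form \eqref{ext}, so it has a link. This happens in exactly two situations:
\begin{itemize}
\item at $0$, for $(k,k')=(k,k+1)$ and $\tau=\gm_a$;
\item at $\infty$, for $(k,k')=(i,i^*)$ and $\tau=u_{i,a}$.
\end{itemize}

\begin{lem}\label{glue}
The matrices $X^{k'k}$ can be chosen so that all these links are non-zero.
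\end{lem}
\begin{proof}
A link between $M^k$ and $M^{k'}$ depends only on the matrices $X^{j'j}$ with $k\leq j<j'\leq k'$. We claim that adding a matrix $Y$ to $X^{k'k}$ changes it by a non-zero linear function of $Y$.

Let $e$ and $e'$ be the generators of type $\tau$ in the completions of $M^k$ and $M^{k'}$. Let $\tilde e$ be a lift of $e'$ to the $\tau$-component, so that $(\theta-q)\tilde e=ge$. Write $e'=\sum_\mu b_\mu y^{k'}_\mu$, and let $c_\nu$ be the $e$-coordinate of $y^k_\nu$. After the change we have
\[
(\theta-q)\tilde e=\Big(g+\sum_{\mu,\nu}b_\mu Y_{\mu\nu}c_\nu\Big)e+\xi,
\]
where $\xi$ lies in the sum of the other lines of $M^k$. The operator $\theta-q$ is bijective on these lines, so $\xi$ can be removed by modifying the lift $\tilde e$. Hence the link changes by the constant term of $\sum_{\mu,\nu}b_\mu Y_{\mu\nu}c_\nu$. Pick $\mu,\nu$ with $b_\mu c_\nu\neq0$. This constant term is non-zero if the only non-zero entry of $Y$ is a suitable monomial $Y_{\mu\nu}$. The claim follows.

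Now choose the matrices $X^{k'k}$ in order of increasing $k'-k$. At each step it suffices to avoid finitely many affine hyperplanes of the complex vector space $M_\ell(R)$.
\end{proof}

From now on, $M$ is the connection \eqref{total} with all links non-zero. For $p$ large, the matrix of $M$ in the basis $(z^{pk}y^k)_k$ is a polynomial in $z$. Hence $M$ is regular at $0$. In the basis $(t^{pk}y^k)_k$, again for $p$ large, the matrix has the form
\begin{equation}\label{form}
\La z^r+A_0+A_1z^{-1}+\dots+A_dz^{-d},
\end{equation}
where $\La$ is diagonal and each $u_{i,a}$ occurs in it exactly twice.

\section{Unsolvability of the inverse problem}\label{sec4}

In this section we prove the following estimate.

\begin{thm}\label{bound}
The connection $M$ of Section \ref{sec3} satisfies
\[
\dft(M)\geq r\left(\frac{N^2-1}{180\,m}-2N(2m+1)\right).
\]
\end{thm}

Fix arbitrary admissible lattices $H,L$ of $M$, and put
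\[
E:=E(H,L),\qquad D:=\Phi(E)+Pr\ell.
\]
For $x,w\in\Z^I$, let $E^k(x,w)$ denote the bundle of the layer $M^k$ with parameters $(x,w)$.

\subsection{Comparison of the layers}
We first show that a single function $x$ approximately describes the lattices of all the layers.

\begin{prop}\label{compare}
There exists $x\in\Z^I$ such that $\Phi(E^{i^*}(x,-x))\leq10D$ for all $1\leq i\leq P$.
\end{prop}
\begin{proof}
The subconnections $F_k$ define subbundles $0=E_0\subset E_1\subset\dots\subset E_{2P}=E$. The induced lattices on $M^k$ are admissible, so
\[
E_k/E_{k-1}=E^k(x^k,w^k)=:E^k
\]
for some $x^k,w^k\in\Z^I$. Put $\varphi_0:=h^0(E(-1))$ and $\varphi_1:=h^1(E(-1))$, so that $D=\varphi_0+\varphi_1+Pr\ell$.

\smallskip
\noindent{\bf Step 1.} Apply Lemmas \ref{split} and \ref{mono} to the subquotients $F_{k+1}/F_{k-1}$ at $0$, and to the subquotients $F_{i^*}/F_{i-1}$ at $\infty$. Since all links are non-zero, we obtain the pointwise inequalities
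\begin{equation}\label{ineq}
x^1\geq x^2\geq\dots\geq x^{2P},\qquad w^i\geq w^{i^*}-r\quad(1\leq i\leq P).
\end{equation}
Consequently
\[
\eps_i:=\|x^i-x^{i^*}\|+\|w^i-w^{i^*}+r\|=\deg E^i-\deg E^{i^*}+r\ell.
\]
Summing, for $0\leq i\leq P$ we get
\begin{equation}\label{sum}
0\leq\eps_1+\dots+\eps_i=\deg E_i-\deg(E/E_{2P-i})+ir\ell.
\end{equation}

\smallskip
\noindent{\bf Step 2.} By \eqref{Phi}, for every $k$ we have
\begin{equation}\label{subq}
\deg E_k\leq h^0(E_k(-1))\leq\varphi_0,\qquad \deg(E/E_k)\geq-h^1((E/E_k)(-1))\geq-\varphi_1.
\end{equation}
Then \eqref{sum} with $i=P$ shows that each $\eps_i$ is at most $D$. Put $x:=x^1$. By \eqref{ineq},
\begin{equation}\label{close}
\|x^k-x\|\leq\eps_1\leq D,\qquad \|w^i-w^{i^*}\|\leq\eps_i+r\ell\leq2D.
\end{equation}

\smallskip
\noindent{\bf Step 3.} For $0\leq i\leq P$, the relations \eqref{sum} and \eqref{subq} give
\begin{align*}
\deg E_i&\geq\deg(E/E_{2P-i})-Pr\ell\geq-\varphi_1-Pr\ell,\\
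\deg E_{2P-i}&=\varphi_0-\varphi_1-\deg(E/E_{2P-i})\\
&\geq\varphi_0-\varphi_1-\deg E_i-Pr\ell\geq-\varphi_1-Pr\ell.
\end{align*}
Hence $h^1(E_k(-1))=h^0(E_k(-1))-\deg E_k\leq D$ for every $k$. The sequence $0\to E_{k-1}\to E_k\to E^k\to0$ now yields $h^0(E^k(-1))\leq\varphi_0+D$ and $h^1(E^k(-1))\leq D$. Thus
\begin{equation}\label{3D}
\Phi(E^k)\leq3D,\qquad 1\leq k\leq 2P.
\end{equation}

\smallskip
\noindent{\bf Step 4.} Let $1\leq i\leq P$. By (L1) and \eqref{deg}, $E^i$ is the sum of the line bundles $\Oc(x^i_a+w^i_a)$. So \eqref{3D} reads $\|x^i+w^i\|\leq3D$. Together with \eqref{close}, this gives
\[
\|w^{i^*}+x\|\leq\|w^{i^*}-w^i\|+\|w^i+x^i\|+\|x-x^i\|\leq6D,\qquad \|x^{i^*}-x\|\leq D.
\]
By \eqref{lip2} and \eqref{3D}, we conclude that $\Phi(E^{i^*}(x,-x))\leq3D+6D+D$.
\end{proof}

\subsection{Functions with small second differences}
For a function $g$ on a cyclic group, put $(\Dl_sg)(a):=g(a+s)-g(a)$. The following is a discrete version of Marchaud's inequality \cite{Mar27}.

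\begin{lem}\label{march}
Let $g\colon\Z/N\Z\to\Z$ satisfy $\|\Dl_{2^\nu}^2\,g\|\leq C$ for $0\leq\nu<m$. Then $\|g-\kappa\|\leq mC$ for some integer $\kappa$.
\end{lem}
\begin{proof}
Let $C'$ be the maximum of $\|\Dl_{2^\nu}g\|$ for $0\leq \nu<m$. We have $2\Dl_s=\Dl_{2s}-\Dl_s^2$, and $2^m\equiv1$ modulo $N$. Hence $2C'\leq C'+C$, that is, $C'\leq C$.

Every $s\in\Z/N\Z$ is a sum of at most $m$ powers of two, so $\|\Dl_sg\|\leq mC$. Summing over $s$, we obtain $\sum_{a,b}|g(b)-g(a)|\leq NmC$. Thus $\|g-g(a)\|\leq mC$ for some $a$.
\end{proof}

\subsection{Proof of Theorem \ref{bound}}
Let $x$ be as in Proposition \ref{compare}. Consider the layer (L2) labelled by $(h,s)$. By \eqref{deg}, its block indexed by the even element $a$ contributes to $E^{i^*}(x,-x)$ a direct summand of degree
\[
x_{a+h}+x_{a+s}-x_a-x_{a+s+h}+\delta=(\Dl_hx)(a)-(\Dl_hx)(a+s)+\delta.
\]
There are $N\leq D$ blocks, and $|\delta|\leq1$. Since $\Phi$ is additive and bounds the absolute value of the degree, we obtain
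\[
\sum_{a\text{ even}}|(\Dl_hx)(a)-(\Dl_hx)(a+s)|\leq11D.
\]
Comparing the two values $s=1$ and $s=h+1$, we get
\[
\sum_{a\text{ even}}|(\Dl_h^2x)(a+1)|\leq22D,\qquad h=2,4,\dots,2^m.
\]
Hence the function $g(j):=x_{2j-1}$ on $\Z/N\Z$ satisfies the hypothesis of Lemma \ref{march} with $C=22D$. So there is an integer $\kappa$ such that
\[
\sum_{a\text{ odd}}|x_a-\kappa|\leq22mD.
\]

Now consider the layer (L3). The bundle $E_{\mc B_*}(x,-x)$ is a direct summand of $E^{P^*}(x,-x)$, so $\Phi(E_{\mc B_*}(x,-x))\leq10D$. By Lemma \ref{oper} and \eqref{lip2},
\[
\frac{r(N^2-1)}{4}=\Phi(E_{\mc B_*}(\kappa,-\kappa))\leq10D+44mD\leq45mD.
\]
Since $D=\Phi(E)+2rN(2m+1)$, and the lattices $H,L$ were arbitrary, Theorem \ref{bound} follows. \qed

\subsection{Proof of Theorem \ref{main}}
Take $m=18$. Then $N=262143$ and $P=37$, and
\[
P\ell=2N(2m+1)=19398582<2\cdot10^7<\frac{N^2-1}{180\,m}.
\]
Choose $P\ell$ eigenvalues of $\La$ of multiplicity exactly two, and label them $u_{i,a}$. The resulting connection $M$ has positive defect, by Theorem \ref{bound}.

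Let $M'$ be the direct sum of the rank one connections
\[
\theta y=\Big(\lambda z^r+\frac1{2\ell}\Big)y,
\]
where $\lambda$ runs over the remaining diagonal entries of $\La$. The connection $M\oplus M'$ is regular at $0$. After a permutation of the basis, it has a matrix of the form \eqref{form} with the given leading coefficient $\La$.

The connections $M$ and $M'$ have no type in common, either at $0$ or at $\infty$. By Lemma \ref{split}, every admissible lattice of $M\oplus M'$ is a direct sum of admissible lattices of $M$ and $M'$. Hence $\dft(M\oplus M')\geq\dft(M)>0$, and Lemma \ref{equiv} concludes the proof. \qed

\section{Optimality of the counterexamples}\label{sec5}

\subsection{Necessity of logarithms}
In our examples, each double eigenvalue of $\La$ carries a Jordan block of the formal monodromy. Some logarithmic terms are unavoidable, by the following classical argument, which goes back to J.\,Plemelj (cf.\ \cite{AB94,BMM06}). It contains Turrittin's theorem.

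\begin{prop}\label{plemelj}
Let $M$ be regular at $0$. Assume that $\widehat M_\infty$ has a basis with $\theta e_j=q_je_j$, where the $q_j$ are polynomials in $z$ of degree at most $r$. Then $\dft(M)=0$.
\end{prop}
\begin{proof}
Fix an admissible $H$. All the lattices $L=\bigoplus_jt^{-w_j}\Oc_\infty e_j$ are admissible, and $h^0(E(H,L)(-1))=0$ when the $w_j$ are very negative. Among the bundles with this vanishing property, choose one of maximal degree, say $E\cong\bigoplus_j\Oc(a_j)$. All the $a_j$ are non-positive.

Suppose that some $a_j$ is negative. The values at $\infty$ of the global sections of $E$ then form a proper subspace of $L/tL$. This subspace does not contain the class of some $t^{-w_k}e_k$. Let $E'$ be obtained by increasing $w_k$ by one. A section of $E'(-1)$ is a section of $E$ whose value at $\infty$ is a multiple of that class. This value must vanish, so the section is a section of $E(-1)$, and it is zero. This contradicts the maximality of $\deg E$.
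\end{proof}

\begin{rem}
The formal monodromy is diagonal in the boundary value problems of \cite{Cot21}, and under the hypotheses of Sabbah's theorem \cite{Sab21}. Proposition \ref{plemelj} shows that such data can always be realized after integer shifts of the formal exponents. Theorem \ref{main} shows that this fails once Jordan blocks of size two are allowed.
\end{rem}

\subsection{The size of the defect}
A connection $M$ is \emph{unramified of rank at most $r$} if $\widehat M_\infty$ has a basis $e$ with
\begin{equation}\label{LT}
\theta e=(Q(z)+J)e,
\end{equation}
where $Q$ is a diagonal polynomial matrix of degree at most $r$ without constant term, and $J$ is a constant matrix commuting with $Q$. This is the Levelt--Turrittin normal form in the absence of ramification \cite[Ch.\,3]{vdPS03}. The following proof combines Deligne's choice of exponents with Bolibruch's bound on the gaps of the splitting type \cite{AB94}.

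\begin{prop}\label{upper}
If $M$ is regular at $0$, unramified of rank at most $r$, and of dimension $n$, then $\dft(M)\leq rn(n-1)$.
\end{prop}
\begin{proof}
Choose the basis in \eqref{LT} so that the eigenvalues of $J$ have real parts in $[0,1)$, and let $L$ be its span. Let $H$ be the admissible lattice at $0$ whose residue has eigenvalues with real parts in $[0,1)$.

A subconnection or a quotient of $M$ splits at $\infty$ along the eigenspaces of $Q$, and the lattices induced on it again have exponents with real parts in $[0,1)$. The degree of its bundle is the sum of the exponents at $\infty$ minus the sum of the exponents at $0$. Hence its slope lies in $(-1,1)$.

Write $E(H,L)\cong\bigoplus_j\Oc(a_j)$ with $a_1\geq\dots\geq a_n$. The bound on the slope of $E$ gives $a_n\leq0\leq a_1$. Suppose that $a_k-a_{k+1}>r$, and put $F:=\bigoplus_{j\leq k}\Oc(a_j)$. The $\Oc$-linear map $F\to(E/F)(r)$ induced by $\theta$ vanishes, so $F$ comes from a subconnection. The bounds on the slopes of $F$ and $E/F$ give $a_k\leq0\leq a_{k+1}$, a contradiction. Thus all the gaps are at most $r$, and $|a_j|\leq r(n-1)$ for all $j$.
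\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The upper bound is Proposition \ref{upper}. The connection of Section \ref{sec3} has dimension $n=4N(2m+1)$, with $N=2^m-1$, and its leading coefficient is diagonal with all eigenvalues double. For all large $m$, Theorem \ref{bound} gives
\[
\dft(M)\geq\frac{rN^2}{360\,m}=\frac{rn^2}{5760\,m(2m+1)^2}.
\]
Since $m\leq\log_2n$, the lower bound follows.
\end{proof}

\begin{rem}
We do not know the least number of double eigenvalues for which Theorem \ref{main} holds, nor whether the factor $(\log n)^3$ in Theorem \ref{main2} can be removed.
\end{rem}

\end{document}
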